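\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\Bad}{\mathbf{Bad}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ggm}{G/\Gamma}

\title[Bounded orbits of flows and lacunary sets]{Bounded orbits of arbitrary flows and of lacunary sets on finite volume homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice in a connected Lie group $G$. We determine all one parameter subgroups of $G$, diagonalizable or not, for which the points of $G/\Gamma$ with bounded orbit form a \emph{hyperplane absolute winning} set. The winning property holds more generally for every \emph{lacunary} subset of $G$, with no algebraic structure assumed, and the growth condition defining lacunarity cannot be relaxed. The same method shows that weighted badly approximable points are hyperplane absolute winning on every smooth nondegenerate manifold.
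\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected Lie group and $\Gamma$ a lattice in $G$. For a subset $F\subset G$ put
$$E(F):=\{x\in\ggm: Fx\text{ is bounded}\}.$$
Boundedness in $\ggm$ is decided on finitely many \emph{noncompact irreducible factors} $G_i/\Gamma_i$ (see \S\ref{S:5}). Here $G_i$ is an adjoint semisimple group without compact factors, given with a surjective homomorphism $\pi_i:G\to G_i$, and $\Gamma_i$ is an irreducible nonuniform lattice. If $G$ is semisimple without compact factors and $\Gamma$ is irreducible and nonuniform, there is a single factor and $\pi_1=\Ad$. A one parameter subgroup $\{g_t\}$ is \emph{quasiunipotent} if all eigenvalues of $\Ad\, g_1$ have modulus one. Its \emph{expanding horospherical subgroup} is the connected subgroup corresponding to the generalized eigenspaces of $\Ad\,g_1$ with eigenvalues of modulus greater than one.

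\begin{theorem}\label{T:flow}
Let $F=\{g_t:t\in\RR\}$ be any one parameter subgroup of $G$. Then $E(F)$ is hyperplane absolute winning (HAW) if and only if
\begin{equation}\label{e:cond}
\text{each $\pi_i(F)$ is either bounded or not quasiunipotent.}
\end{equation}
If \eqref{e:cond} fails, $E(F)$ lies in a countable union of submanifolds of positive codimension. If \eqref{e:cond} holds and $H$ is the expanding horospherical subgroup, then moreover $\{h\in H:\{g_thx:t\ge0\}\text{ is bounded}\}$ is HAW on $H$ for every $x\in\ggm$.
\end{theorem}

The group structure of $F$ turns out to be irrelevant for the winning property. Let $F$ be a subset of an adjoint semisimple group, and fix a compact neighborhood $\Omega$ of the identity. For an integer $k\ge0$, let $\nu_F(k)$ be the least number of translates $\Omega g$ needed to cover
$$\{g\in F: e^k\le\|\Ad\, g\|<e^{k+1}\}.$$
We call $F$ \emph{lacunary} if $\nu_F$ is bounded. This depends neither on $\Omega$ nor on the operator norm. For instance, any sequence with $\inf_n\|\Ad\,g_{n+1}\|/\|\Ad\,g_n\|>1$ is lacunary.

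\begin{theorem}\label{T:lac}
\begin{enumerate}
\item If $F\subset G$ and each $\pi_i(F)$ is lacunary, then $E(F)$ is HAW.
\item Suppose that $G$ is adjoint semisimple and $\ggm$ is not compact. For every function $\omega\ge1$ with $\omega(k)\to\infty$ there is $F\subset G$ with $\nu_F\le\omega$ and $E(F)=\emptyset$.
\end{enumerate}
\end{theorem}

HAW sets are \emph{thick}, that is, of full Hausdorff dimension in every nonempty open set, and they are stable under countable intersection. Kleinbock and Margulis \cite{KM96} characterized the flows for which $E(F)$ is thick. Theorem \ref{T:flow} says that $E(F)$ is HAW for every one of them.

An, Guan and Kleinbock \cite{AGK} conjectured that $E(F)$ is HAW for $\Ad$-diagonalizable $F$, and proved this on $\SL_3(\RR)/\SL_3(\ZZ)$. The results closest to ours are the following.
\begin{enumerate}
\item An, Ghosh, Guan and Ly \cite{AGGL} treated $\Ad$-semisimple flows on quotients of products of $\SL_2(\RR)$. Their theorem is our starting point.
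\item Wu \cite{Wu2}, building on \cite{BNY1,Wu1}, recently proved the whole conjecture, together with its horospherical version, for $\Ad$-semisimple flows on any $\ggm$. Such flows always satisfy \eqref{e:cond}. What is new in Theorem \ref{T:flow} is that the flow may have a unipotent part, which, unlike an elliptic part, cannot be discarded. Such flows already occur in the setting of \cite{AGGL}: take $\Gamma=\SL_2(\ZZ[\sqrt2])$ and
$$g_t=\left(\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\begin{pmatrix}1&t\\0&1\end{pmatrix}\right).$$
\item Kleinbock and Neckrasov \cite{KN} asked for conditions on an arbitrary subset $F$ under which $E(F)$ is thick. They proved thickness for quasi-rays in certain cones of a diagonalizable subgroup. Along such a quasi-ray the largest root increases by a definite amount at each step, so Theorem \ref{T:lac} applies and shows that $E(F)$ is HAW. For lacunary sequences of matrices acting on a torus, a theorem of the same kind is due to Broderick, Fishman and Kleinbock \cite{BFK}.
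\end{enumerate}

Our argument also works on submanifolds. For $\bw=(w_1,\dots,w_d)$ with $w_i>0$ and $\sum w_i=1$, let $\Bad(\bw)$ be the set of $y\in\RR^d$ with $\inf_{q\ge1}\max_i q^{w_i}\mathrm{dist}(qy_i,\ZZ)>0$, where $q$ runs over the positive integers. A map into $\RR^d$ is \emph{nondegenerate} if at every point its partial derivatives of positive order span $\RR^d$. Smooth always means $C^\infty$.

\begin{theorem}\label{T:bad}
Let $U\subset\RR^m$ be open and $f:U\to\RR^d$ smooth and nondegenerate. Then $f^{-1}(\Bad(\bw))$ is HAW on $U$.
\end{theorem}

For analytic curves this is due to Beresnevich, Nesharim and Yang \cite{BNY2}, and for analytic manifolds to Datta and Shao \cite{DS}. Without analyticity, full dimension was proved in \cite{Ya}, and a winning property for planar curves in \cite{ABV}.

Section \ref{S:2} collects what we need about games and polynomials. In \S\ref{S:3} we state a winning criterion for irreducible lattices, Proposition \ref{P:key}, which is proved in \S\ref{S:4}. The three theorems are deduced in \S\ref{S:5}. We end with some remarks.
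\begin{enumerate}
\item The proof treats each $g\in F$ separately and does not use the auxiliary diagonal flows of \cite{BNY1,Wu1,Wu2}. As long as $g$ stretches Bob's ball to a long set, of length $e^L$ say, Alice maintains a Diophantine condition on \emph{all} rational subspaces of the Lie algebra, with a margin exponential in $L$. The main point (Lemma \ref{L:few}) is that at most one subspace of each dimension can come close to violating it.
\item The form of this condition, and the use of intersections to obtain uniqueness, are inspired by the linearization method of Dani and Margulis \cite{DM} and its effective version by Lindenstrauss, Margulis, Mohammadi and Shah \cite{LMMS}. Estimates that improve with the time remaining are also central to \cite{BNY1}. That Alice can avoid algebraic sets by deleting hyperplanes is an idea from \cite{FKMS}.
\item By Theorem \ref{T:lac}(2), no weaker upper bound on $\nu_F$ that tends to infinity suffices. We do not prove that $E(F)$ fails to be HAW for \emph{every} non-lacunary set $F$.
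\end{enumerate}

\section{Preliminaries on games and polynomials}\label{S:2}

Balls are closed and Euclidean. The open $\delta$-neighborhood of an affine hyperplane is called a \emph{slab of width $\delta$}.

\subsection{Hyperplane absolute game}
Let $U\subset\RR^m$ be open and $\beta\in(0,\frac13)$. Bob opens with a ball $B_0\subset U$. When he has played $B_i$, of radius $\rho_i$, Alice deletes a slab of width at most $\beta\rho_i$, and he answers with a ball $B_{i+1}\subset B_i$ that misses the slab and has radius at least $\beta\rho_i$. A set $S$ is \emph{HAW on $U$} if for every $\beta$ Alice can force $\bigcap B_i$ to meet $S$. The notion passes to manifolds through charts.

\begin{lemma}\label{L:haw}
\begin{enumerate}
\item HAW sets are thick, and countable intersections of HAW sets are HAW.
\item The HAW property is local, and is preserved by diffeomorphisms and by taking preimages under submersions.
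\item Let $Z\subset U$ be relatively closed and contained in a countable union of smooth hypersurfaces. A set that is HAW on $U\setminus Z$ is HAW on $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) and (2) see \cite{BFKRW,KW,AGK}. They imply that the open set $U\setminus Z$ in (3) is HAW on $U$. Alice follows a strategy for it until Bob's ball lies in $U\setminus Z$, and then changes to a strategy for the given set. If that moment never comes, the radii do not tend to zero, and she wins because the set is dense.
\end{proof}

\subsection{Hyperplane potential game}
Here the parameters are $\beta\in(0,1)$ and $\gamma>0$. After Bob has played $B_i$, Alice deletes at most countably many slabs, whose widths $\delta_{i,k}$ satisfy
\begin{equation}\label{e:legal}
\sum_k\delta_{i,k}^\gamma\le(\beta\rho_i)^\gamma.
\end{equation}
Bob then plays any ball $B_{i+1}\subset B_i$ with $\rho_{i+1}\ge\beta\rho_i$. If $\rho_i\to0$, we write $x_\infty$ for the common point of his balls.

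\begin{lemma}\label{L:pot}
Let $S\subset U$. Suppose that for all $\beta,\gamma$ and $B_0\subset U$, Alice can ensure that whenever $\rho_i\to0$, the point $x_\infty$ lies in $S$ or in a deleted slab. Then $S$ is HAW on $U$.
\end{lemma}

This is the equivalence of the two games \cite[Theorem C.8]{FSU}, applied to $S\cup(\RR^m\setminus U)$, with Alice waiting until Bob's ball lies in $U$. For the restriction to $\rho_i\to0$ see \cite[Remark 2.4]{AGK}.

\subsection{Polynomials}
Write $\|P\|_B=\sup_{x\in B}\|P(x)\|$. Let $P,\tilde P$ be polynomial maps of degree at most $D$ from $\RR^m$ to a Euclidean space, and let $B$ be a ball of radius $r$. With constants depending only on $D$ and the dimensions:
\begin{enumerate}
\item[(P1)] $\|\partial_jP\|_B\ll r^{-1}\|P\|_B$;
\item[(P2)] $\|P\|_{B'}\gg(r'/r)^D\|P\|_B$ for every ball $B'\subset B$ of radius $r'$;
\item[(P3)] some $x\in B$ satisfies both $\|P(x)\|\gg\|P\|_B$ and $\|\tilde P(x)\|\gg\|\tilde P\|_B$;
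\item[(P4)] $\|P\|_B\ll\|P\|_{B^*}$ for every $B^*\subset B$ with at least half the measure of $B$.
\end{enumerate}
The first two follow from equivalence of norms and Taylor's formula. The last is the Remez inequality, and it implies the third.

\begin{lemma}\label{L:sub}
Given $m$ and $D$, there is $\theta>0$ such that the following holds for all small $\eta>0$. Let $Q\neq0$ be a real polynomial of degree at most $D$, and $B$ a ball of radius $r$. There are $r_1,\dots,r_D\in[\eta r,r)$, and a rule assigning to each $s$ and each ball $B^{(s)}\subset B$ of radius at most $r_s$ a family of $O(1)$ slabs of width $\eta^\theta r_s$, such that every $x\in B^{(1)}\cap\dots\cap B^{(D)}$ with $|Q(x)|<\eta\|Q\|_B$ lies in one of the assigned slabs.
\end{lemma}

\begin{proof}
Rescale so that $r=1$ and $\|Q\|_B=1$. Then all derivatives of $Q$ are $O(1)$ on $B$, and $\max_{|\alpha|\le D}|\partial^\alpha Q(x)|\gg1$ for $x\in B$. Put $\eta_s=\eta^{4^{-s}}$, $r_s=\eta_s^2$ and $\theta=4^{-D}/2$. To a ball $B^{(s)}$ with center $z$ assign the slabs around the hyperplanes
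$$\{y: R(z)+\nabla R(z)\cdot(y-z)=0\},$$
where $R$ runs over the derivatives of $Q$ of order $s-1$ with $\nabla R(z)\ne0$.

Let $x$ be as in the statement. For small $\eta$ there is a least $s\le D$ with $\max_{|\alpha|=s}|\partial^\alpha Q(x)|\ge\eta_s$, and $s\ge1$. So some derivative $R$ of order $s-1$ has $|R(x)|<\eta_{s-1}=\eta_s^4$ and $\|\nabla R(x)\|\ge\eta_s$. Since $\|x-z\|\le\eta_s^2$, we get $\|\nabla R(z)\|\ge\eta_s/2$ and $|R(z)+\nabla R(z)\cdot(x-z)|\ll\eta_s^4$. The distance from $x$ to the hyperplane is thus $O(\eta_sr_s)$, which is less than $\eta^\theta r_s$ for small $\eta$.
\end{proof}

\section{The irreducible case}\label{S:3}

Throughout \S\ref{S:3} and \S\ref{S:4}, $G$ is connected, adjoint and semisimple without compact factors, and $\Gamma$ is irreducible and nonuniform. Our aim is the following special case.

\begin{proposition}\label{P:irr}
\begin{enumerate}
\item If $F\subset G$ is lacunary, then $E(F)$ is HAW.
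\item Let $\{g_t\}$ be a one parameter subgroup which is not quasiunipotent, with expanding horospherical subgroup $H$. Then $\{g_t\}$ is lacunary, and for every $x\in\ggm$ the set of $h\in H$ with $\{g_thx:t\ge0\}$ bounded is HAW on $H$.
\end{enumerate}
\end{proposition}

We regard $G$ as a subgroup of $\SL(\fg)$, where $\fg$ is its Lie algebra, and put $N=\dim\fg$. A Euclidean norm on $\fg$ induces one on the exterior algebra $V=\bigwedge\fg$. Both $G$ and $\fg$ act on $V$, and we write the action of $\fg$ with a dot. The Killing form, extended to $V$, is denoted by $\langle\ ,\ \rangle$. Its invariance gives $\|g^{-1}\|\asymp\|g\|$. For a smooth map $\varphi$ into $G$ put $D_j\varphi=(\partial_j\varphi)\varphi^{-1}\in\fg$, so that
$$\partial_j(\varphi v)=D_j\varphi\cdot(\varphi v),\qquad D_j(g\varphi)=gD_j\varphi\qquad(v\in V,\ g\in G).$$
As there are no compact factors, $\fg$ has a basis $X_1,\dots,X_N$ of nilpotent elements. The map $\Psi(x)=\exp(x_1X_1)\cdots\exp(x_NX_N)$ is then polynomial, and it is a diffeomorphism near $0$.

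By the arithmeticity theorem \cite[Chapter IX]{Ma}, we are in at least one of two cases. In each we define a set $\cV\subset V$ of test vectors.

\smallskip
\textbf{Case A: $\Gamma$ is arithmetic.} There is a lattice $\fg_\ZZ\subset\fg$, closed under brackets, such that $\fg_\ZZ\otimes\QQ$ is a simple Lie algebra over $\QQ$ and $\Gamma$ is commensurable with the stabilizer of $\fg_\ZZ$. We take a basis of $\fg_\ZZ$ to be orthonormal. For a rational subspace $W\subset\fg$ let $p_W$ be the wedge product of a basis of $W\cap\fg_\ZZ$, with $p_{\{0\}}=1$. Put
$$\cV=\{p_W:0<\dim W<N\}.$$
No $p_W\in\cV$ is annihilated by $\fg$, since $W$ is not an ideal.

\smallskip
\textbf{Case B: $G$ has real rank one.} Write $\fg=\fn^-\oplus\mathfrak m\oplus\mathfrak a\oplus\fn^+$ as usual, and let $p^\pm$ be the wedge product of a basis of $\fn^\pm$. By \cite{GR}, the cusps of $\Gamma$ come from finitely many $\Gamma$-orbits of disjoint horoballs with cocompact complement. In linear terms, there is a set $\cV\subset Gp^+$ of pairwise non-proportional vectors, one for each horoball, such that \eqref{e:mahler} below holds and such that, for some $c>0$, no $g\in G$ makes two of them shorter than $c$.

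\smallskip
In both cases, for $S\subset G$,
\begin{equation}\label{e:mahler}
S\Gamma\text{ is bounded in }\ggm\iff\inf\{\|gp\|:g\in S,\ p\in\cV\}>0.
\end{equation}
In Case A this is Mahler's criterion together with \cite[Theorem 1.13]{Rag}.

The following criterion is the heart of the paper. It will be proved in \S\ref{S:4}.

\begin{proposition}\label{P:key}
Let $U\subset\RR^m$ be open, $\varphi:U\to G$ smooth, $(g_n)$ a sequence in $G$, and $T_n=\log\|g_n\|$. Assume that
\begin{enumerate}
\item[(i)] $\sup_T\#\{n:T\le T_n\le T+1\}<\infty$,
\end{enumerate}
and that for some $\kappa\in(0,1)$ and all large $n$,
\begin{enumerate}
\item[(ii)] $\max_j\|g_nD_j\varphi(x)\|\ge\kappa e^{T_n}$ for all $x\in U$;
\item[(iii)] $\|g_n\varphi p\|_B\ge e^{\kappa T_n}$ for all $p\in\cV$ and all balls $B\subset U$ of radius $e^{-\kappa T_n}$.
\end{enumerate}
Then $\{x\in U:\text{the sequence }g_n\varphi(x)\Gamma\text{ is bounded}\}$ is HAW on $U$.
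\end{proposition}

Condition (iii) can be checked by representation theory. Given a simple factor $G'$ of $G$, write $V=V^{G'}\oplus V'$, where $V'$ is the sum of the nontrivial irreducible $G'$-submodules, and let $v'$ be the component of $v$ in $V'$.

\begin{lemma}\label{L:exp}
Suppose there are $G'$ and $l,\lambda>0$ such that
\begin{equation}\label{e:exp}
\|g_n\varphi v\|_B\gg(r/T_n)^l\big(\|v\|+e^{\lambda T_n}\|v'\|\big)
\end{equation}
for all large $n$, all $v\in V$ and all balls $B\subset U$ of small enough radius $r$. If $T_n\to\infty$, then {\rm(iii)} holds for all small $\kappa$.
\end{lemma}

\begin{proof}
We claim that $\|p'\|\gg\|p\|^{-s}$ on $\cV$ for some $s\ge0$. In Case B we have $p'=p$ and $\|p\|\gg1$. In Case A, the largest ideal of $\fg$ inside the annihilator of $p$ is rational and proper, hence zero. So $p'\ne0$. The projection $v\mapsto v'$ has algebraic entries and $p$ is integral, so the claim is Liouville's inequality.

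It follows that $\|p\|+e^{\lambda T_n}\|p'\|\gg e^{\lambda T_n/(s+1)}$, and any $\kappa$ with $(l+1)\kappa<\lambda/(s+1)$ will do.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:irr}, assuming Proposition \ref{P:key}]
(1) We may assume that $F$ is unbounded. Then $F\subset\bigcup_n\Omega g_n$ for a sequence satisfying (i), and it suffices to treat this sequence. Splitting it into finitely many parts and using Lemma \ref{L:haw}(1), we may assume that for one simple factor $G'$ the component of $g_n$ in $G'$ has norm $\asymp e^{T_n}$. Given $h_0\in G$, take $\varphi(x)=\Psi(x)h_0$ on a small open ball $U$ about $0$. Then $x\mapsto\varphi(x)\Gamma$ parametrizes a neighborhood of $h_0\Gamma$. Condition (ii) holds because the $D_j\varphi(x)$ form a basis of $\fg$ for each $x\in\overline U$.

Decompose $V$ into irreducible $G$-modules, and let $V_0$ be one of them. If $0\ne v\in V_0$, then $\varphi(U)v$ spans $V_0$. By compactness, $\|R\varphi v\|_U\gg\|R\|\|v\|$ for all $R\in\mathrm{End}(V_0)$ and $v\in V_0$. So (P2) gives, for some $l$,
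$$\|g_n\varphi v\|_B\gg r^l\,\|g_n|_{V_0}\|\,\|v\|\qquad(v\in V_0).$$
Here $\|g_n|_{V_0}\|\ge1$, the determinant being $1$. If $G'$ acts nontrivially on $V_0$, then the highest restricted weight of $V_0$ is, on the positive chamber, at least a positive multiple of the highest root of $G'$. The Cartan decomposition then gives $\|g_n|_{V_0}\|\gg e^{\lambda T_n}$ for some $\lambda>0$. This proves \eqref{e:exp}, so Proposition \ref{P:key} applies.

(2) Let $g_t=k_ta_tu_t$ be the Jordan decomposition into commuting elliptic, $\RR$-diagonalizable and unipotent parts. As $a_t$ is nontrivial, $\|g_t\|\asymp|t|^ke^{\lambda_0|t|}$ for $|t|\ge1$, with some $k\ge0$ and $\lambda_0>0$. Hence $\{g_t\}$ is lacunary, and $(g_n)_{n\ge1}$ satisfies (i) with $T_n\asymp n$.

Write $x=h_0\Gamma$, and take the polynomial map $\varphi(y)=\exp(y)h_0$ on an open ball $U$ in the Lie algebra $\fh$ of $H$. Condition (ii) holds because $\|g_n|_\fh\|\asymp\|g_n\|$. Choose a simple factor $G'$ in which $a_t$ has nontrivial component. Let $V_0$ be as above, let $e^{\mu}$ be the largest eigenvalue of $a_1$ on $V_0$, and let $\mathrm{pr}$ be the corresponding spectral projection. Then $\mu\ge0$, and $\mu>0$ if $G'$ acts nontrivially on $V_0$.

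An $H$-fixed eigenvector of $a_1$ generates $V_0$ under the non-expanded subalgebra of $\fg$, so its eigenvalue is $e^\mu$. Thus $\mathrm{pr}$ is the identity on $V_0^H$. For $0\ne v\in V_0$, the span of $Hh_0v$ contains a nonzero $H$-fixed vector, and so $\mathrm{pr}(\varphi v)$ is not identically zero. Now $k_tu_t$ has polynomial growth, so compactness and (P2) give
$$\|g_n\varphi v\|_B\gg(r/n)^le^{\mu n}\|v\|\qquad(v\in V_0)$$
for some $l$. Again \eqref{e:exp} holds and Proposition \ref{P:key} applies.
\end{proof}

\section{Proof of Proposition \ref{P:key}}\label{S:4}

We begin with an estimate from linear algebra.

\begin{lemma}\label{L:ker}
Let $\Phi$ be an integer matrix with $N$ columns and $\|\Phi\|\le R$, where $R\ge1$. Let $M\subset\RR^N$ be its kernel. Then for all $\xi\in\RR^N$,
$$\|p_M\|\le R^N,\qquad\|\xi\wedge p_M\|\le NR^N\|\Phi\xi\|.$$
\end{lemma}

\begin{proof}
Choose rows $y_1,\dots,y_s$ forming a basis of $M^\perp$, and let $y=y_1\wedge\dots\wedge y_s$. Then $\|p_M\|=\|p_{M^\perp}\|\le\|y\|\le R^s$. Also $\|\xi\wedge p_M\|\le\mathrm{dist}(\xi,M)\|y\|$. The right side is the norm of the contraction of $y$ with $\xi$, which is at most $R^{s-1}\sum_i|y_i\cdot\xi|$.
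\end{proof}

Now let $f:\RR^m\to G$ be a polynomial map of degree at most $D$, let $B$ be a ball of radius $r$, and let $T\ge L>0$. Fix an index $j$ and put $\xi=e^{-T}D_jf$. Since $\det f=1$, this is a polynomial map of bounded degree. We assume that for some constant $C$,
\begin{equation}\label{e:setup}
r\ge C^{-1}e^{L-T},\qquad C^{-1}\le\|\xi(x)\|\le C,\qquad|\langle\xi(x),\xi(x)\rangle|\le Ce^{-T}\qquad(x\in B).
\end{equation}
By (P1), a vector that stays small on $B$ is almost annihilated by $\xi$:
\begin{equation}\label{e:flat}
\|\xi\cdot fv\|_B=e^{-T}\|\partial_j(fv)\|_B\ll e^{-L}\|fv\|_B\qquad(v\in V).
\end{equation}

Put $b=4N$ and $A=b^{N+1}$, and let $\varepsilon>0$. We attach to each $p\in\cV$ a polynomial $Q_p$ and an exponent $\varepsilon_p$ as follows:
\begin{align*}
Q_p&=\|fp\|^2+\|fp\|^{2A^d}\|\xi\wedge fp\|^2,&\varepsilon_p&=\varepsilon b^{-d}&&\text{in Case A, for }p\in\textstyle\bigwedge^d\fg;\\
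Q_p&=\|fp\|^2,&\varepsilon_p&=\varepsilon&&\text{in Case B.}
\end{align*}
We say that $B$ is \emph{$L$-safe} if $\|Q_p\|_B\ge e^{\varepsilon_pL}$ for all $p\in\cV$. We say that $p$ is \emph{critical} if $\|Q_p\|_B\le e^{2\varepsilon_pL}$.

\begin{lemma}\label{L:few}
There is $\varepsilon_0>0$, depending only on $G$, with the following property. Let $0<\varepsilon\le\varepsilon_0$, and let $L$ be large in terms of $G,\Gamma,\varepsilon,m,D,C$. If \eqref{e:setup} holds and $B$ is $L$-safe, then at most $N$ elements of $\cV$ are critical.
\end{lemma}

\begin{proof}[Proof in Case A]
Take $\varepsilon_0=A^{-N}$. We write $o(1)$ for quantities that are $O(1/L)$, uniformly in $f$, $B$, $T$ and the subspaces involved. For a rational subspace $W$ put
$$h_W=L^{-1}\log\|fp_W\|_B^2,\qquad q_W=L^{-1}\log\|\xi\wedge fp_W\|_B^2\in[-\infty,\infty).$$
Then $q_W\le h_W+o(1)$ and $q_{\{0\}}=o(1)$. By (P3), if $d=\dim W$ and $0<d<N$, safety gives
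\begin{equation}\label{e:safe}
\max\{h_W,\ A^dh_W+q_W\}\ge\varepsilon b^{-d}+o(1),
\end{equation}
while if $p_W$ is critical, then
\begin{equation}\label{e:crit}
\max\{h_W,\ A^dh_W+q_W\}\le2\varepsilon b^{-d}+o(1).
\end{equation}
We show that there is at most one critical subspace of each dimension.

\emph{Step 1: annihilators and intersections.} By \eqref{e:safe} we have $h_W>0$ for $0<\dim W<N$, and clearly $h_\fg=0$. So $\|fp_W\|_B\ge1$ for all $W$. Under this hypothesis, quantitative nondivergence \cite[Theorem 5.2]{KM98} says that the proportion of $x\in B$ for which $f(x)\fg_\ZZ$ has a nonzero vector shorter than $c$ is $O(c^\alpha)$, where $\alpha>0$ and the implied constant depend only on $m,N,D$. By Minkowski's second theorem, there is therefore a set $B^*$, of at least half the measure of $B$, on which the unimodular lattice $f(x)\fg_\ZZ$ has a basis of vectors of norm $O(1)$.

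Let $x\in B^*$. Declaring such a basis orthonormal changes all norms by bounded factors. The structure constants in this basis are bounded, and they are integers because $f(x)$ is an automorphism of $\fg$. Hence the linear maps
$$X\mapsto X\cdot f(x)p_W\qquad\text{and}\qquad X\mapsto\big(X\wedge f(x)p_W,\ X\wedge f(x)p_{\tilde W}\big)$$
have integer matrices, of norms $O(\|fp_W\|_B)$ and $O(\|fp_W\|_B+\|fp_{\tilde W}\|_B)$. Their kernels are $f(x)M$ and $f(x)(W\cap\tilde W)$, where $M=\{X\in\fg:X\cdot p_W=0\}$. Apply Lemma \ref{L:ker} with the vector $\xi(x)$, use \eqref{e:flat} for the first map, and pass from $B^*$ to $B$ by (P4). This gives
\begin{equation}\label{e:ann}
h_M\le Nh_W+o(1),\qquad q_M\le(N+1)h_W-2+o(1),
\end{equation}
and, with $h=\max\{h_W,h_{\tilde W}\}$,
\begin{equation}\label{e:int}
h_{W\cap\tilde W}\le Nh+o(1),\qquad q_{W\cap\tilde W}\le Nh+\max\{q_W,q_{\tilde W}\}+o(1).
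\end{equation}

\emph{Step 2: a critical subspace almost contains $\xi$.} Let $W$ be critical of dimension $d$, and let $M$ be as above. By \eqref{e:crit}, $h_W\le\varepsilon/(2N)+o(1)$. So \eqref{e:ann} gives
$$h_M\le\varepsilon/2+o(1),\qquad q_M\le\varepsilon-2+o(1).$$
The second bound shows that $M\ne\{0\}$, and we know that $M\ne\fg$. Thus \eqref{e:safe} applies to $M$. Since $\varepsilon\le A^{-N}$, we have $A^{\dim M}h_M+q_M\le-1$, and therefore $h_M\ge\varepsilon b^{1-N}+o(1)$. By \eqref{e:ann} and $b=4N$, this forces $h_W\ge\varepsilon b^{-N}$. Inserting this in \eqref{e:crit}, we obtain
\begin{equation}\label{e:close}
q_W\le\varepsilon-A^d\varepsilon b^{-N}=\varepsilon(1-bA^{d-1}).
\end{equation}

\emph{Step 3: uniqueness.} Suppose that $W\ne\tilde W$ are both critical of dimension $d$. Put $I=W\cap\tilde W$ and $d'=\dim I\le d-1$. By \eqref{e:crit}, \eqref{e:int} and \eqref{e:close},
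$$h_I\le2N\varepsilon b^{-d}+o(1)\le\tfrac12\varepsilon b^{-d'}+o(1),\qquad q_I\le\varepsilon(2-bA^{d-1}).$$
As $b\ge12$, the second bound shows that $I\ne\{0\}$. Moreover
$$A^{d'}h_I+q_I\le\varepsilon A^{d-1}+\varepsilon(2-bA^{d-1})\le-\varepsilon.$$
So $I$ violates \eqref{e:safe}, a contradiction.
\end{proof}

\begin{proof}[Proof in Case B]
By the Bruhat decomposition, $G$ moves any two non-proportional vectors of the cone $\RR Gp^+$ to $s_+p^+$ and $s_-p^-$ for some scalars $s_\pm$. Using $\exp\mathfrak a$ we can arrange $|s_+|=|s_-|$. For two distinct elements of $\cV$ we then have $|s_\pm|\gg1$, since they cannot both be short. As $\langle p^+,p^-\rangle\ne0$, it follows that
\begin{equation}\label{e:sep}
|\langle p,\tilde p\rangle|\gg1\qquad\text{for distinct }p,\tilde p\in\cV.
\end{equation}

Consider the compact semialgebraic set of triples $(X,v,\tilde v)$ of unit vectors with $X\in\fg$ and $v,\tilde v\in\RR Gp^+$. If $\langle v,\tilde v\rangle\ne0$, then $v$ and $\tilde v$ are not proportional, because $\langle p^+,p^+\rangle=0$. Their common annihilator is then conjugate to $\mathfrak m$, on which the Killing form is definite. So the right side of
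\begin{equation}\label{e:loj}
|\langle v,\tilde v\rangle|^\mu\ll\|X\cdot v\|+\|X\cdot\tilde v\|+|\langle X,X\rangle|
\end{equation}
vanishes only where $\langle v,\tilde v\rangle=0$. By the \L ojasiewicz inequality \cite[Corollary 2.6.7]{BCR}, \eqref{e:loj} holds for some $\mu\ge1$. Take $\varepsilon_0=1/(4\mu)$.

Suppose that $p\ne\tilde p$ are critical. Choose $x\in B$ by (P3) for $fp$ and $f\tilde p$, and let $X,v,\tilde v$ be the unit vectors along $\xi(x)$, $f(x)p$, $f(x)\tilde p$. The right side of \eqref{e:loj} is $O(e^{-L})$ by \eqref{e:setup} and \eqref{e:flat}. The left side is $\gg e^{-2\varepsilon\mu L}\ge e^{-L/2}$ by \eqref{e:sep}. This is impossible for large $L$.
\end{proof}

We can now describe Alice's strategy.

\begin{proof}[Proof of Proposition \ref{P:key}]
The statement is local, so we may assume that $\varphi=(\Psi\circ\psi)h_0$ with $h_0\in G$ and $\psi:U\to\RR^N$ smooth. We use Lemma \ref{L:pot}. Fix $\beta$, $\gamma$ and $B_0\subset U$, and assume that $\rho_i\to0$. For $0<\rho<\rho_0$ let $B[\rho]$ be the first of Bob's balls with radius at most $\rho$. Its radius exceeds $\beta\rho$. By (i) we have $T_n\to\infty$. We are free to discard finitely many $n$, and do so whenever $T_n$ needs to be large.

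\emph{Passing to polynomials.} Let $B_{n,0}=B[e^{-\kappa T_n/2}]$, with center $z_n$. Let $\psi_n$ be the Taylor polynomial of $\psi$ at $z_n$ of degree $\lceil6/\kappa\rceil$, and put
$$\varphi_n=(\Psi\circ\psi_n)h_0,\qquad f_n=g_n\varphi_n.$$
These are polynomial maps into $G$ of degree bounded independently of $n$, and Alice knows them once $B_{n,0}$ is played. On $B_{n,0}$, the difference $\varphi_n-\varphi$ and its first derivatives are $O(e^{-3T_n})$. Hence on that ball
\begin{equation}\label{e:taylor}
f_n(g_n\varphi)^{-1}=\mathrm{id}+O(e^{-T_n}),\qquad D_j\varphi_n=D_j\varphi(z_n)+O(e^{-\kappa T_n/2}).
\end{equation}
Choose $j$ by applying (ii) at $z_n$, and put $\xi_n=e^{-T_n}D_jf_n=e^{-T_n}g_nD_j\varphi_n$. On $B_{n,0}$ we have $\|\xi_n\|\asymp1$ by \eqref{e:taylor}, and $\langle\xi_n,\xi_n\rangle=O(e^{-2T_n})$ by invariance of the Killing form.

\emph{The strategy.} Let $\varepsilon=\min\{\varepsilon_0,\kappa\}$ and $\varepsilon'=\varepsilon b^{-N}$, so that $\varepsilon'\le\varepsilon_p\le\varepsilon$. Let $Q_{n,p}$ be the polynomials attached to $f_n$ and $\xi_n$, let $D'\ge1$ bound their degrees, and put $\delta=\varepsilon'/(2D')$. Let $L_*$ be a large constant. Implied constants below do not depend on $L_*$. Define
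$$L_{n,k}=(1-\delta)^k(1-\kappa/2)T_n,\qquad B_{n,k}=B[e^{L_{n,k}-T_n}]\qquad(0\le k\le k(n)),$$
where $k(n)$ is the first $k$ with $L_{n,k}\le L_*$. Then \eqref{e:setup} holds for $f_n$, $B_{n,k}$, $T_n$, $L_{n,k}$ with a fixed $C$. Call $(n,k)$ \emph{safe} if $B_{n,k}$ is $L_{n,k}$-safe for the polynomials $Q_{n,p}$.

Suppose that Bob has just played $B_{n,k}$, that $k<k(n)$, and that $(n,k)$ is safe. By Lemma \ref{L:few} at most $N$ vectors $p$ are critical. For each of them Alice applies Lemma \ref{L:sub} to $Q_{n,p}$ on $B_{n,k}$, with
$$\eta=e^{-\varepsilon'\delta L_{n,k}},$$
and obtains radii $r_1,\dots,r_{D'}$. When Bob later plays $B[r_s]$, she deletes the slabs assigned to $s$ and that ball. She deletes nothing else.

\emph{The moves are legal.} Fix a turn $i$ and put $\ell_n=T_n+\log\rho_i$. If $(n,k)$ causes a deletion at this turn, then $\beta r_s<\rho_i\le r_s$ for some $s$, and so
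$$\beta^2\eta\, e^{L_{n,k}-T_n}\le\rho_i\le e^{L_{n,k}-T_n}.$$
For large $L_*$ this gives $L_{n,k}/2\le\ell_n\le L_{n,k}$. Thus $\ell_n\ge L_*/2$, and for each $n$ only $O(1)$ values of $k$ occur. Each of them contributes $O(1)$ slabs, of width at most $\beta^{-1}e^{-\theta\varepsilon'\delta\ell_n}\rho_i$. By (i), the left side of \eqref{e:legal} is
$$\ll\rho_i^\gamma\sum_{n:\ \ell_n\ge L_*/2}e^{-\gamma\theta\varepsilon'\delta\ell_n}\ll\rho_i^\gamma\, e^{-\gamma\theta\varepsilon'\delta L_*/2}.$$
So \eqref{e:legal} holds at every turn if $L_*$ is large.

\emph{Alice wins.} Suppose that $x_\infty$ lies in no deleted slab. We show by induction on $k$ that every $(n,k)$ is safe. For large $n$ the ball $B_{n,0}$ contains a ball of radius $e^{-\kappa T_n}$. So (iii) and \eqref{e:taylor} give $\|Q_{n,p}\|_{B_{n,0}}\gg e^{2\kappa T_n}$, and $(n,0)$ is safe.

Let $(n,k)$ be safe with $k<k(n)$, and write $L=L_{n,k}$. If $p$ is critical, then Lemma \ref{L:sub} gives
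$$\|Q_{n,p}\|_{B_{n,k+1}}\ge Q_{n,p}(x_\infty)\ge\eta\, e^{\varepsilon_pL}\ge e^{\varepsilon_p(1-\delta)L}.$$
If $p$ is not critical, then (P2) gives
$$\|Q_{n,p}\|_{B_{n,k+1}}\gg e^{-D'\delta L}e^{2\varepsilon_pL}\ge e^{3\varepsilon_pL/2},$$
so the left side exceeds $e^{\varepsilon_pL}$ when $L_*$ is large. Hence $(n,k+1)$ is safe.

Finally let $B=B_{n,k(n)}$. Safety gives $\|Q_{n,p}\|_B\ge1$, and hence $\|f_np\|_B\gg1$, for all $p\in\cV$. The radius of $B$ is at most $e^{L_*-T_n}$. The gradient of $\log\|f_np\|$ is $O(e^{T_n})$ on $B$, because all the $D_jf_n$ are. Therefore $\|f_n(x_\infty)p\|$ is bounded below by a positive constant independent of $n$ and $p$. By \eqref{e:taylor} the same is true of $\|g_n\varphi(x_\infty)p\|$, and by \eqref{e:mahler} the sequence $g_n\varphi(x_\infty)\Gamma$ is bounded.
\end{proof}

\section{Proofs of the main theorems}\label{S:5}

Let $G$ again be any connected Lie group. Divide its Lie algebra by the radical and then by the compact simple ideals, and let $\bar G$ be the adjoint group of the quotient. The image $\bar\Gamma$ of $\Gamma$ in $\bar G$ is a lattice, and the map $\ggm\to\bar G/\bar\Gamma$ is proper (see \cite[\S5]{KM96} and \cite[\S6]{BQ}). By \cite[Theorem 5.22]{Rag}, $\bar G=\prod G_i$ and $\bar\Gamma$ is commensurable with a product of irreducible lattices $\Gamma_i\subset G_i$. The factors named in the introduction are those $G_i/\Gamma_i$ that are not compact. Thus for $S\subset G$,
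\begin{equation}\label{e:red}
S\Gamma\text{ is bounded in }\ggm\iff\pi_i(S)\Gamma_i\text{ is bounded in }G_i/\Gamma_i\text{ for all }i.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:lac}]
(1) By \eqref{e:red}, the preimage of $E(F)$ in $G$ is the intersection of the preimages of the sets $E(\pi_i(F))$ under the submersions $G\to G_i/\Gamma_i$. It is HAW by Proposition \ref{P:irr}(1) and Lemma \ref{L:haw}. Since $G\to\ggm$ is a surjective local diffeomorphism, $E(F)$ is HAW.

(2) Let $K_1\subset K_2\subset\cdots$ be compact sets whose interiors cover $\ggm$. Each point of $K_j$ has a neighborhood that some element of $G$ moves off $K_j$. So there is a finite set $F_j\subset G$, containing the identity, with $F_jx\not\subset K_j$ for every $x\in\ggm$. Choose $g_j\to\infty$ so fast that the sets $F_jg_j$ meet pairwise disjoint collections of shells $\{e^k\le\|\Ad\,g\|<e^{k+1}\}$, and that $\omega(k)\ge\#F_j$ on the shells met by $F_jg_j$. Then $F=\bigcup_jF_jg_j$ has $\nu_F\le\omega$, and $Fx\not\subset K_j$ for all $x$ and $j$.
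\end{proof}

\begin{proof}[Proof of Theorem \ref{T:flow}]
Assume \eqref{e:cond}. Each $\pi_i(F)$ is lacunary, trivially or by Proposition \ref{P:irr}(2), so $E(F)$ is HAW by Theorem \ref{T:lac}. The homomorphism $\pi_i$ maps $H$ onto the expanding horospherical subgroup of $\pi_i(F)$, and factors with $\pi_i(F)$ bounded impose no condition. So the statement about $H$ follows from \eqref{e:red}, Proposition \ref{P:irr}(2) and Lemma \ref{L:haw}.

The converse is due to Kleinbock and Margulis \cite{KM96}, and we recall the argument. Suppose that some $\pi_i(F)$ is unbounded and quasiunipotent. Up to a bounded commuting factor it is a unipotent group $\exp(\RR X)$ with $X\ne0$, and the two groups have the same points with bounded orbit. By Ratner's theorem \cite{Rat}, the closure of $\exp(\RR X)h\Gamma_i$ is $hM\Gamma_i/\Gamma_i$, where $M$ is a closed connected subgroup with
\begin{equation}\label{e:tube}
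\Ad(h^{-1})X\in\mathrm{Lie}(M).
\end{equation}
Only countably many $M$ occur \cite[\S2]{DM}. If the orbit is bounded, then $M$ contains no nontrivial connected normal subgroup of $G_i$, since such subgroups have dense orbits by irreducibility. For such $M$, \eqref{e:tube} defines a proper analytic subset of $G_i$. Hence $E(F)$ lies in a countable union of submanifolds of positive codimension. It is therefore not thick, and not HAW.
\end{proof}

We turn to Theorem \ref{T:bad}. Let $G$ and $\Gamma$ be the adjoint images of $\SL_{d+1}(\RR)$ and $\SL_{d+1}(\ZZ)$. We use the notation of \S\ref{S:3}, Case A, with $G'=G$. The group $\mathrm{GL}_{d+1}$ acts on $V$ and preserves $V'$. Index the matrix units $E_{ij}$ by $0\le i,j\le d$, and order the weights so that $w_1\le\dots\le w_d$. Put
$$Y=\diag(1,-w_1,\dots,-w_d),\qquad g_t=\exp(tY),\qquad u(y)=\mathrm{id}+\sum_{i=1}^dy_iE_{0i}.$$
By the Dani correspondence (see \cite{Kl,BNY1}), $y\in\Bad(\bw)$ if and only if $(g_nu(y)\Gamma)_{n\ge1}$ is bounded. Let $V^{\le0}$ be the sum of the eigenspaces of $Y$ in $V'$ with nonpositive eigenvalue, and let $\mathrm{pr}^+$ be the projection of $V'$ onto the sum of the others. Statements like the next lemma go back to Shah \cite{Sh}. We give a direct proof of the version we need.

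\begin{lemma}\label{L:jet}
Let $f$ be smooth and nondegenerate, and $0\ne v\in V'$. Then the function $x\mapsto\mathrm{pr}^+(u(f(x))v)$ does not vanish to infinite order at any point.
\end{lemma}

\begin{proof}
Suppose that it does so at $x=0$, and that the derivatives of $f$ of orders $1,\dots,l$ span $\RR^d$ there. In the Taylor series of $f$ substitute $x_j=s^{M+(l+1)^j}$, with $M$ a large integer. The monomials of degree at most $l$ become distinct powers of $s$, lower than those coming from all other monomials. We obtain $\hat f\in\RR[[s]]^d$ such that $1,\hat f_1,\dots,\hat f_d$ are linearly independent over $\RR$, and $u(\hat f)v\in V^{\le0}\otimes K$, where $K=\RR((s))$.

The Wronskian matrix $R$, whose $i$-th row is the $i$-th derivative of $(1,\hat f)$, is invertible over $K$. By the Bruhat decomposition, $u(\hat f)R^{-1}=q_1^{-1}\sigma q_2$ with $q_1,q_2$ invertible and lower triangular, and $\sigma$ a permutation matrix. The top row of $u(\hat f)R^{-1}$ is $(1,0,\dots,0)$, so $\sigma$ fixes the index $0$. Put $\tau=q_2R=\sigma^{-1}q_1u(\hat f)$. Lower triangular matrices preserve $V^{\le0}\otimes K$, by the ordering of the weights. We now drop that ordering and replace $Y$ by $\sigma^{-1}Y\sigma$, which only permutes the $w_i$. Then
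$$y:=\tau v\in V^{\le0}\otimes K,\qquad y\ne0.$$

From $\tau=q_2R$ we see that $(d\tau/ds)\tau^{-1}=J+J^-$, where $J^-$ is lower triangular and the nonzero entries of $J$ are exactly those just above the diagonal. Grade $V$ by the eigenvalues of $\diag(0,-1,\dots,-d)$. Then $J$ raises degrees by one, and $J^-$ does not raise them. Since $dy/ds=(J+J^-)\cdot y$, the nonzero component of $y$ of highest degree is annihilated by $J$. This component lies in $V^{\le0}\otimes K$, which is stable under diagonal matrices. A diagonal matrix over $K$ conjugates $J$ to the real matrix
$$J_0=\sum_{i=1}^d(w_i+\dots+w_d)^{1/2}E_{i-1,i}.$$
Hence $J_0$ annihilates a nonzero vector of $V^{\le0}\otimes K$, and so also a nonzero $z\in V^{\le0}$.

The entries of $J_0$ were chosen so that $[J_0,J_0^{\top}]=Y$. For the inner product on $V$ induced by $\mathrm{tr}(X_1X_2^\top)$ we get
$$0\ge(Y\cdot z,z)=\|J_0^\top\cdot z\|^2-\|J_0\cdot z\|^2=\|J_0^\top\cdot z\|^2.$$
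So $z$ is annihilated by the Lie algebra generated by $J_0$ and $J_0^\top$, which contains $Y$. The eigenvalue of $\mathrm{ad}\,Y$ on $E_{01}$ exceeds $1$, while its eigenvalues on the other $E_{i-1,i}$ are less than $1$. So this algebra contains $E_{01}$. Repeated brackets with $J_0$ give all $E_{0i}$, and transposition gives all $E_{i0}$, for $i\ge1$. These generate $\fg$. Thus $z$ is $G$-invariant, which contradicts $0\ne z\in V'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:bad}]
Let $Z=\{x\in U:\nabla f_d(x)=0\}$. By nondegeneracy, $Z$ is covered by the hypersurfaces $\{\partial^\alpha f_d=0,\ \nabla\partial^\alpha f_d\ne0\}$. By Lemma \ref{L:haw}, it suffices to apply Proposition \ref{P:key} to $\varphi=u\circ f$ on a small neighborhood of a point $x_0\notin Z$.

We have $T_n=(1+w_d)n+O(1)$, which gives (i). Condition (ii) follows from
$$g_nD_j\varphi=\sum_ie^{(1+w_i)n}(\partial_jf_i)E_{0i}.$$
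By Lemma \ref{L:jet} and since $\dim V'<\infty$, there is $l$ such that the linear map taking $v\in V'$ to the $l$-jet of $\mathrm{pr}^+(\varphi v)$ at $x_0$ is injective. The same then holds uniformly near $x_0$. Taylor's formula gives $\|\mathrm{pr}^+(\varphi v)\|_B\gg r^l\|v\|$ for $v\in V'$ and all balls $B$ near $x_0$ of small radius $r$. As $g_n$ expands the image of $\mathrm{pr}^+$ exponentially and $G$ fixes the complement of $V'$, we obtain \eqref{e:exp}. Lemma \ref{L:exp} now gives (iii), and the theorem follows.
\end{proof}

\end{document}
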